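\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\dd}{\mathbb D}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}
\newcommand{\hh}{\mathsf h}
\newcommand{\Lap}{\mathsf L}
\newcommand{\Dil}{\mathsf D}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Av}{Av}

\title{Supercritical Gaussian Multiplicative Chaos\\ for complex i.i.d.\ matrices}
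\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an $N\times N$ matrix with complex i.i.d.\ entries. For every $\gamma>2\sqrt2$ we prove that the measure $|\det(X-\zeta)|^\gamma d^2\zeta$, suitably normalized, converges inside the unit disc to the atomic, supercritical Gaussian Multiplicative Chaos. Together with the known subcritical and critical results, this determines the limit for all $\gamma>0$. We deduce the Fyodorov--Hiary--Keating conjecture in the bulk for these matrices: the maximum of the log-characteristic polynomial, centered at $\frac1{\sqrt2}(\log N-\frac34\log\log N)$, converges to a randomly shifted Gumbel law. Both results are new for the Ginibre ensemble as well. General entries are handled by a comparison theorem that needs neither Dyson Brownian motion nor the matching of third and fourth moments.
\end{abstract}

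\tableofcontents

\section{Introduction}

The eigenvalues of a large matrix $X$ with i.i.d.\ centered entries of variance $1/N$ spread uniformly over the unit disc $\dd$. Their deviation from the uniform law is recorded by the field
\[
\Phi_N(\zeta):=\log|\det(X-\zeta)|+\frac N2(1-|\zeta|^2),\qquad \zeta\in\dd .
\]
For the complex Ginibre ensemble, Rider and Vir\'ag \cite{RV} showed that this field is asymptotically Gaussian with covariance $-\frac12\log|\zeta-\zeta'|$. One therefore expects $e^{\gamma\Phi_N}d^2\zeta$ to behave like a Gaussian Multiplicative Chaos (GMC), with a phase transition at
\[
\gamma_c:=2\sqrt2 .
\]

For $0<\gamma<\gamma_c$ this was proved for the complex Ginibre ensemble by Bourgade, Dubach, Hartung and Keles \cite{BDHK}, and for real and complex i.i.d.\ matrices by Cipolloni and Landon \cite[Theorem 1.2]{CL}. Cai, Fang and Guo \cite{CFG} then reached $\gamma=\gamma_c+O((\log N)^{-1/2})$ for complex entries, on compact subsets of $\dd$.

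For fixed $\gamma>\gamma_c$ the mass sits on the few microscopic regions where $\Phi_N$ is within $O(1)$ of its maximum. For Gaussian fields the limit is then a stable random measure directed by the critical chaos \cite{MRV,BL,BH}. For matrices, this phase is tied to the predictions of Fyodorov, Hiary and Keating \cite{FHK} on the maximum. Tightness and convergence of the centered maximum are known for the circular $\beta$ ensembles \cite{CMN,PZ}. In two dimensions only the leading order has been available. The maximum is $(\frac1{\sqrt2}+o(1))\log N$ by Lambert \cite{La} in the Ginibre case and by Cipolloni and Landon \cite{CLmax} for i.i.d.\ matrices; see also \cite{LLZ} for Coulomb gases and \cite[Corollary 1.7]{CL} for the free energy. The second order term and the convergence of the remainder were predicted in \cite{La}.

This paper treats the whole supercritical phase, and with it the maximum.

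\subsection{Definition of model and main results}

We work under the hypotheses of \cite{CL} in the complex case.

\begin{defn}
A complex i.i.d.\ matrix is an $N\times N$ matrix whose entries are independent copies of $N^{-1/2}\chi$, where $\E\chi=\E\chi^2=0$, $\E|\chi|^2=1$, and all moments of $\chi$ are finite. We set $\kappa:=\E|\chi|^4-2\ge-1$. If $\chi$ is Gaussian, the matrix is called Ginibre and is denoted by $G$.
\end{defn}

Let $h^\kappa$ be the Gaussian field on $\dd$ with mean $-\frac\kappa4(1-|\zeta|^2)^2$ and covariance
\[
-\frac12\log|\zeta-\zeta'|+\frac\kappa4(1-|\zeta|^2)(1-|\zeta'|^2),
\]
and let $\mu'_\kappa$ be its critical chaos, defined in Section \ref{s:gmc}. Put
\[
m_N:=\frac1{\sqrt2}\Big(\log N-\frac34\log\log N\Big),\qquad
\M_N^\gamma(d\zeta):=N e^{\gamma(\Phi_N(\zeta)-m_N)}\,d^2\zeta .
\]

\begin{thm}\label{t:main}
For each $\gamma>2\sqrt2$ there is a constant $c_\gamma\in(0,\infty)$, depending only on $\gamma$, with the following property. For every complex i.i.d.\ matrix, $\M_N^\gamma$ converges in distribution, in the vague topology on $\dd$, to the random measure $\M^\gamma$ determined by
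\begin{equation}\label{e:main}
\E\, e^{-\M^\gamma(\phi)}=\E\exp\Big(-c_\gamma\int\phi^{\gamma_c/\gamma}\,d\mu'_\kappa\Big),\qquad 0\le\phi\in C_c(\dd).
\end{equation}
\end{thm}

Given $\mu'_\kappa$, the limit is a purely atomic stable measure of index $\gamma_c/\gamma$. By the one-point asymptotics in \cite[Theorem 1.4]{CL}, $\M^\gamma_N$ agrees, up to a convergent deterministic density, with
\[
N^{(\gamma-\gamma_c)^2/8}(\log N)^{3\gamma/(2\gamma_c)}\,\frac{|\det(X-\zeta)|^\gamma}{\E|\det(X-\zeta)|^\gamma}\,d^2\zeta .
\]
Thus Theorem \ref{t:main}, \cite{CL} and \cite{CFG} together cover every $\gamma>0$ in the complex case. We do not treat real matrices or the behavior at the unit circle.

\subsubsection{Consequences}

\begin{cor}[Convergence of the maximum]\label{c:max}
There is a universal constant $c_*\in(0,\infty)$ such that, for every complex i.i.d.\ matrix, every compact $K\subset\dd$ with nonempty interior and Lebesgue-null boundary, and every $y\in\mathbb R$,
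\[
\lim_{N\to\infty}\pp\Big[\max_K\Phi_N\le m_N+y\Big]=\E\exp\big(-c_*e^{-2\sqrt2\,y}\mu'_\kappa(K)\big).
\]
\end{cor}

\subsection{Methods}

We first prove Theorem \ref{t:main} for $G$. Around a fixed point, the circle averages of $\Phi_N$ are close to a Brownian motion in the logarithm of the radius, down to the interparticle distance. This follows from a refinement of Kostlan's theorem \cite{Ko}. The Gaussian decay of the Ginibre kernel separates these averages from the eigenvalues farther away. We use these two facts to prove one- and two-point barrier estimates that lose only constant factors. The general scheme is that of branching random walks and the free field \cite{Ai,BDZ,BL}, and the logarithmically curved barrier comes from Roberts \cite{Ro}. A first moment computation, in the spirit of Mecke's characterization of Poisson processes, then gives a differential equation for the Laplace transform of the limit.

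For general $X$ we show that a conjugation-invariant observable has asymptotically the law it would have for $G$ reweighted by an explicit function of $\Tr GG^*$ and $\Tr(GG^*)^2$ (Theorem \ref{t:comp}). The proof is a Lindeberg exchange, as in \cite{TV}, in which we evaluate the third and fourth order terms. Invariance under diagonal unitaries makes the former negligible; this plays the role of the gain from unmatched indices in \cite{SX}, but it works below the microscopic scale. Invariance under $U(2)\times U(2)$ expresses the latter through the two traces.

\subsection{Definition of the critical GMC}\label{s:gmc}

Write $h^\kappa_\epsilon(\zeta)$ for the average of $h^\kappa$ on the circle of radius $\epsilon$ about $\zeta$, and set
\[
\mu'_\kappa:=\lim_{\epsilon\to0}\big(4\log\epsilon^{-1}-\gamma_ch^\kappa_\epsilon(\zeta)\big)\,\epsilon^2e^{\gamma_ch^\kappa_\epsilon(\zeta)}\,d^2\zeta .
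\]
The field $\sqrt2h^0$ is a Dirichlet free field plus an independent harmonic function, and $h^\kappa$ can be realized as $h^0$ plus a random polynomial; see \eqref{e:hdec}. Hence the vague limit exists in probability \cite[Theorem 1.1]{Po}, and it almost surely charges every open set \cite{DRSV,Po}. We abbreviate $h=h^0$ and $\mu'=\mu'_0$.

\subsection{Notation and conventions}

We use $\zeta$ for points of $\dd$, and $z,w$ for points of the plane magnified by $\sqrt N$. The open disc is $D(z,r)$, and $D_t:=D(0,e^t)$. Constants $c,C>0$ may change from line to line, and $\eps_s$ stands for any bound of the form $C\exp(-e^{cs})$. A random variable $\xi$ is \emph{sub-Gaussian of size $a$} if $\E\exp(c\xi^2/a^2)\le2$. We write $\xi\prec a$ if $\pp[|\xi|>N^\epsilon a]\le N^{-D}$ for all $\epsilon,D>0$ and large $N$.

\subsection{Organization of paper}

Section \ref{s:pre} contains the facts we need about the Ginibre process. The barrier estimates are in Section \ref{s:bar}, and the Ginibre case is completed in Section \ref{s:gin}. Section \ref{s:comp}, which can be read independently, proves the comparison theorem. The main results are deduced in Section \ref{s:end}.

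\section{Preliminaries}\label{s:pre}

\subsection{The Ginibre point process}

Let $e_k(z)=z^{k-1}e^{-|z|^2/2}/\sqrt{\pi(k-1)!}$. The eigenvalues of $\sqrt NG$ form the determinantal process $\Z_N$ with kernel $\mathsf K_N(z,w)=\sum_{k\le N}e_k(z)\overline{e_k(w)}$. We write $\Z$ and $\mathsf K$ when $N=\infty$. For compactly supported $f$ and either process, put
\[
\langle f\rangle:=\sum_\lambda f(\lambda)-\frac1\pi\int f .
\]

\begin{prop}\label{p:gin}
Fix $\varrho<1$.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item The law of $\Z$ is invariant under rigid motions. The number of its points in a disc is almost surely a function of the points outside.
\item For real Lipschitz $f$ of compact support, $\Z$ satisfies $\E e^{\langle f\rangle}\le\exp(\frac1{8\pi}\int|\nabla f|^2)$.
\item Let the events $E$ and $E'$ depend on the points in $D(z,r)$ and outside $D(z,r+d)$, respectively. Then $|\Cov(\1_E,\1_{E'})|\le r^2e^{-d^2}$ for $\Z$. For $\Z_N$ the bound is $2r^2e^{-d^2}+Ce^{-cN}$, provided $|z|+r\le\varrho\sqrt N$.
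\item Fix $r$. Let $\Gamma_k$, $k\le N\le\infty$, be independent Gamma variables of shape $k$, and let $J=\{k:\Gamma_k<r^2\}$. The squared moduli of the points outside $D(0,r)$ and the configuration inside can be sampled jointly as follows. The former are $(\Gamma_k)_{k\notin J}$. Given all the $\Gamma_k$, the latter is the determinantal process of the projection onto the span of $(e_k\1_{D(0,r)})_{k\in J}$.
\item The restrictions of $\Z_N$ and $\Z$ to $D(0,\varrho\sqrt N)$ are within $Ce^{-cN}$ in total variation.
\end{enumerate}
\end{prop}

\begin{proof}
The invariance in (i) is classical, and the rigidity is due to Ghosh and Peres \cite{GP}.

Berman proved the inequality in (ii) for centered linear statistics of the spherical ensemble with any number of points \cite{Be1}; see also \cite[Section 1.4]{Be2}. The local limit of that ensemble is $\Z$, and the Dirichlet integral is conformally invariant. So (ii) follows from Fatou's lemma.

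For (iii) we recall the argument of \cite{PDL}. Let $n,n'$ count the points in two disjoint bounded sets $O,O'$ which determine $E,E'$. The variables $n\pm\1_E$ and $n'\pm\1_{E'}$ are increasing. Negative association therefore gives
\[
|\Cov(\1_E,\1_{E'})|\le-\Cov(n,n')=\int_O\int_{O'}|\mathsf K|^2 .
\]
Unbounded $O'$ follow by approximation, and $|\mathsf K(z,w)|^2=\pi^{-2}e^{-|z-w|^2}$. For $\Z_N$, use that $\mathsf K-\mathsf K_N$ is a projection whose diagonal is exponentially small on $O$.

For (iv), let $N<\infty$, $D=D(0,r)$, and let $g$ be bounded and radial outside $D$. The matrix $(\int_{D^c}ge_k\bar e_l)$ is diagonal, so
\[
\E\prod_\lambda g(\lambda)=\det\Big(\int ge_k\bar e_l\Big)_{k,l\le N}
=\sum_J\det\Big(\int_Dge_k\bar e_l\Big)_{k,l\in J}\ \prod_{k\notin J}\E\big[g(\sqrt{\Gamma_k});\Gamma_k\ge r^2\big].
\]
The functions $e_k\1_D$ are orthogonal with squared norms $\pp[\Gamma_k<r^2]$, which gives the claim. The case $N=\infty$ follows by taking limits. Finally, (iv) bounds the distance in (v) by $\sum_{k>N}\pp[\Gamma_k<\varrho^2N]$.
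\end{proof}

\subsection{Circle averages}

For $t\ge0$ define
\[
S_t(z):=-\gamma_c\Big\langle\log_+\frac{e^t}{|\cdot-z|}\Big\rangle,\qquad
\mathfrak m(t):=4t-\frac32\log(1+t),\qquad Y_t(z):=S_t(z)-\mathfrak m(t).
\]
We omit $z$ when it is $0$. The variable $S_t$ is measurable for the $\sigma$-field $\F_t$ generated by the points in $D_t$. Moreover $S_t-\sqrt2e^{2t}$ is nonpositive and nonincreasing in $t$. In particular $Y_0<2$.

In the rest of this subsection the process is $\Z$. The test function of $S_t-S_s$ is Lipschitz with Dirichlet integral $16\pi(t-s)$. If $t-s\le C$, translating it by $w$ changes it by $O((|w|e^{-s})^{1/2})$ in Dirichlet norm. Proposition \ref{p:gin}(ii) therefore gives
\begin{equation}\label{e:mom}
\E e^{q|S_t-S_s|}\le2e^{2q^2(t-s)} .
\end{equation}
Combined with Dudley's chaining bound, it also shows that for $t-s\le C$ and $r\le Ce^s$,
\begin{equation}\label{e:chain}
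\sup_{s\le u\le t}|S_u-S_s|\qquad\text{and}\qquad
\sup_{s\le u\le t,\ |w|\le r}\big|(S_u-S_s)(w)-(S_u-S_s)(0)\big|
\end{equation}
are sub-Gaussian of sizes $(t-s)^{1/2}$ and $(re^{-s})^{1/3}$, respectively.

\begin{lem}\label{l:bm}
For each $s\ge0$ there is, on an enlarged probability space, a standard Brownian motion $B$ independent of $\F_s$ such that, with probability at least $1-\eps_s$,
\[
|S_t-S_s-2B_{t-s}|\le Ce^{-s/5}\qquad\text{for all }s\le t\le(s+2)^4 .
\]
\end{lem}

\begin{proof}
We may assume that $s$ is large. Put $a=e^{2s}$, $b=e^{2t}$, $k_0=a+a^{0.6}$, and use Proposition \ref{p:gin}(iv) with $r=e^s$. Then
\[
S_t-S_s=\sqrt2\sum_k(\ell_k-\E\ell_k),\qquad \ell_k:=\log\big((\Gamma_k\vee a)\wedge b\big).
\]
Let $g_k$ be the standard Gaussian obtained from $\Gamma_k$ by the quantile transform. The quantile inequality of \cite{KMT} states that $|\Gamma_k-k-\sqrt kg_k|\le C(1+g_k^2)$ when $|g_k|\le c\sqrt k$.

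Condition on the event $\mathcal E$ that $|g_k|\le(k\vee a)^{1/20}$ for all $k$, which has probability at least $1-\eps_s$. The variables
\[
d_k:=\ell_k-\E\ell_k-k^{-1/2}g_k\1_{k_0<k\le b}
\]
remain independent. The mean of their sum is at most $\eps_s$ in modulus, by Cauchy--Schwarz and \eqref{e:mom}. The range of $d_k$ has length $O(k^{-0.45})$ if $|k-a|\le a^{0.6}$ or $|k-b|\le b^{0.6}$. It has length $O(k^{-0.9})$ for the other $k\in[a,b]$, and length zero for all remaining $k$. The squared lengths sum to $O(a^{-0.3})$. By Hoeffding's inequality, $|\sum d_k|\le a^{-0.1}$ with probability at least $1-\eps_s$.

Choose $B$ so that $\sqrt2\sum_{k_0<k\le b}k^{-1/2}g_k=2B(\sum_{k_0<k\le b}\frac1{2k})$ for all $b$. The time on the right is $t-s+O(a^{-0.4})$, so the asserted bound holds for each fixed $t$. A union bound over a grid of mesh $e^{-3(s+2)^4}$ extends it to all $t$, since $S_t-\sqrt2e^{2t}$ is monotone.

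The process $B$ is built from $(\Gamma_k)_{k>k_0}$ and independent randomness, while $J\subset[1,k_0]$ on $\mathcal E$. Hence the joint law of $B$ and $\Z\cap D_s$ is within $\eps_s$ of the product law in total variation. Modifying $B$ on an event of probability $\eps_s$ makes them independent.
\end{proof}

\subsection{Results on macroscopic scales}\label{s:macro}

Let $X=G$, with eigenvalues $\sigma_i$. By \cite{RV}, the centered \emph{linear statistics} $\sum f(\sigma_i)$, for smooth real $f$ of polynomial growth, converge jointly to a Gaussian family with covariance
\begin{equation}\label{e:rv}
\frac1{4\pi}\int_\dd\nabla f\cdot\nabla g+\frac12\sum_{k\in\mathbb Z}|k|\hat f(k)\overline{\hat g(k)},
\end{equation}
where the Fourier coefficients are taken on the unit circle. Let $\mathcal H$ be the $\sigma$-field of this family; countably many $f$ generate it. Taking for $f$ logarithmic potentials produces the field $h$.

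Define $H(z):=\gamma_c\big(\Phi_N(z/\sqrt N)-\frac14\big)-\mathfrak m(\frac12\log N)$. Let $H_t(z)$ be $\mathfrak m(t)$ plus the average of $H$ on $\partial D(z,e^t)$. Jensen's formula gives
\begin{equation}\label{e:jensen}
H(z)=H_t(z)+Y_t(z).
\end{equation}

\begin{lem}\label{l:macro}
In distribution, jointly with the linear statistics and locally uniformly on $\{|\zeta|+e^{-u}<1\}$,
\[
H_{\frac12\log N-u}(\sqrt N\zeta)\longrightarrow\hh_u(\zeta):=\gamma_ch_{e^{-u}}(\zeta)-4u .
\]
\end{lem}

\begin{proof}
We have $\E\Phi_N(0)=\frac12\sum_{k\le N}\E\log(\Gamma_k/N)+\frac N2\to\frac14$. The function $\E\Phi_N$ is radial, and its Laplacian is exponentially small on compact subsets of $\dd$. So $\E\Phi_N\to\frac14$ there.

Convolve the circle averages with a fixed smooth radial mollifier. The resulting fields converge in finite-dimensional distributions by \cite{RV}. They are tight by Sobolev embedding, because the determinantal variance formula gives $\operatorname{Var}\sum f(\sigma_i)\le\operatorname{Lip}(f)^2\,\E|\Tr G|^2=\operatorname{Lip}(f)^2$. The mollification errors are of the form $\langle f\rangle$, with Dirichlet norms that vanish with the width of the mollifier. They are uniformly small by Proposition \ref{p:gin}(ii), (v) and chaining.
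\end{proof}

\section{Barrier estimates}\label{s:bar}

Until Section \ref{s:global} the process is $\Z$. For $x>0$ put
\[
\B_t^x(z):=\{Y_u(z)\ge-x\text{ for all }0\le u\le t\},\qquad
U_t^x(z):=\1_{\B_t^x(z)}\,e^{\frac34(x+Y_t(z))} .
\]
By \eqref{e:mom} and $Y_0<2$, we have $\|U^x_t\|_q\le C_{x,q}e^{C_qt}$.

\subsection{The one-point function}

\begin{lem}\label{l:ballot}
Write $\|F\|_{(s)}:=\E|F|+\eps_s\|F\|_2$.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item Let $F,\xi\ge0$ be $\F_s$-measurable. Put $\xi_u=\xi+Y_u-Y_s$ and $\A_t=\{\xi_u\ge0\text{ for }s\le u\le t\}$. Then for $t\ge s$,
\[
\E\big[Fe^{3\xi_t/4};\A_t\big]\le\frac{Ce^{-2(t-s)}}{(1+s\wedge(t-s))^{3/2}}\,\big\|F(1+\xi)e^\xi\big\|_{(s)} .
\]
\item For each $x$ there is a positive linear functional $\nu_x$ on $\bigcup_sL^\infty(\F_s)$ such that, for $\phi\in C_c(\mathbb R)$,
\[
\lim_{t\to\infty}e^{2t}\,\E\big[F\phi(Y_t);\B_t^x\big]=\nu_x(F)\int(x+y)_+e^{-y}\phi(y)\,dy .
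\]
Moreover $\nu_x(1)>0$ for large $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z_t=e^{S_t-S_s-2(t-s)}$, and define
\[
a_t=\E[FZ_t\xi_t;\A_t],\qquad b_t=\E[FZ_t;\A_t],\qquad
\mathfrak n=\|F(1+\xi)\|_{(s)},\qquad \mathfrak e_r=\eps_r\|F(1+\xi)\|_2 .
\]
Suppose that $s\le r\le t\le(r+2)^4$. Apply Lemma \ref{l:bm} at time $r$, followed by Girsanov's theorem. In an expectation weighted by $FZ_t$, this replaces $Z_t$ by $Z_r(1+O(e^{-r/5}))$ and the path after time $r$ by
\begin{equation}\label{e:step}
\xi_{r+u}=\xi_r+2B_u+\ell(u)+O(e^{-r/5}),\qquad \ell(u)=\frac32\log\frac{1+r+u}{1+r},
\end{equation}
with $B$ a Brownian motion independent of $\F_r$. If the integrand is bounded by $C(1+|\xi_t|)$, the exceptional event contributes at most $\mathfrak e_r$, by H\"older's inequality and \eqref{e:mom}.

If $t\le2r+1$, the last two terms in \eqref{e:step} are bounded. So the path lies between the two paths $\xi_r\pm C+2B$. Optional stopping and the reflection principle give
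\begin{align}
|a_t-a_r|&\le Ce^{-r/5}a_r+Cb_r+\mathfrak e_r,\notag\\
b_t&\le C(1+t-r)^{-1/2}(a_r+b_r)+\mathfrak e_r,\notag\\
\E[FZ_te^{-\xi_t/4};\A_t]&\le C(1+t-r)^{-3/2}(a_r+b_r)+\mathfrak e_r.\label{e:last}
\end{align}
Iterate the first two bounds along $r\mapsto2r+1$, starting from $s$. Each step multiplies $a+Cb$ by at most $1+C'(1+r)^{-1/2}$ and adds $\mathfrak e_r$. Thus $a_t+b_t\le C\mathfrak n$ for all $t$. Inserting this into the same bounds shows that $b_t\le Ct^{-1/2}\mathfrak n$ for $t\ge2s+1$, and that $a_t$ has a limit with
\begin{equation}\label{e:ainf}
|a_\infty-a_s|\le Cb_s+C(1+s)^{-1/2}\mathfrak n .
\end{equation}
Now use \eqref{e:last} with $r=s\vee\frac{t-1}2$ and with $Fe^\xi$ in place of $F$. This proves (i), because
\[
1=Z_te^{\xi-\xi_t}e^{-2(t-s)}\Big(\frac{1+t}{1+s}\Big)^{3/2}.
\]

For (ii), let $F,\xi$ be bounded and use \eqref{e:step} with $r=t^{1/4}$. Put $d=t-r$. By \eqref{e:mom}, the event $\xi_r>t^{1/3}$ contributes $O(e^{Cr-t^{1/3}})$ and can be discarded. By concavity, $\frac ud\ell(d)\le\ell(u)\le\ell(d)$. Hence, given that $\xi_r+2B+\ell$ ends at $y>0$, the probability that it stays positive lies between
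\[
1-e^{-\xi_ry/(2d)}\qquad\text{and}\qquad1-e^{-(\xi_r+\ell(d))y/(2d)} .
\]
For bounded $y$ the density of the endpoint is $(1+o(1))(8\pi d)^{-1/2}$. Since $\ell(d)b_r\to0$, we obtain
\[
t^{3/2}\,\E[FZ_t\phi(\xi_t);\A_t]\longrightarrow\frac{a_\infty}{2\sqrt{8\pi}}\int_0^\infty y\phi(y)\,dy .
\]
Apply this with $\xi=(x+Y_s)_+$ and with $F\1_{\B_s^x}e^{S_s-2s}$ in place of $F$. As $e^{S_t-2t}=e^{Y_t+2t}(1+t)^{-3/2}$, the limit in (ii) follows, with $\nu_x(F)=a_\infty/(2\sqrt{8\pi})$.

Finally take $F=1$, divide \eqref{e:ainf} by $x$, and let $x\to\infty$. This gives
\[
\liminf_{x\to\infty}e^{2s}a_\infty/x\ \ge\ \E e^{S_s}-C(1+s)^{-1/2}\|e^{S_s}\|_{(s)} .
\]
The right side is positive for large $s$, because $\E e^{S_s}\ge1$ and $\|e^{S_s}\|_2\le Ce^{Cs}$.
\end{proof}

Taking $\xi=(x+Y_s)_+$ in (i), first with $s=0$ and then with general $s$, we get
\begin{equation}\label{e:one}
\E U_t^x\le C(1+x)e^xe^{-2t},\qquad
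\pp[E\cap\B_t^x]\le C_xe^{Cs}\,\pp[E]^{1/4}e^{-2t}\quad\text{for }E\in\F_s .
\end{equation}
The second bound is trivial if $s>t$.

\subsection{Decoupling of smooth statistics}

\begin{lem}\label{l:dec}
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item If $0\le s\le t-1$ and $J\ge0$ is a function of the points outside $D_{s+1/2}$, then
\[
\E\big[U_s^xe^{2|Y_t-Y_s|}J\big]\le C_xe^{-2s}\Big(\E\big[e^{2|Y_t-Y_s|}J\big]+\eps_se^{C(t-s)}\|J\|_8\Big).
\]
\item Let $j\ge-3$ be an integer, and let $f$ be supported in $D_{t-j}$ with Lipschitz constant at most $Me^{-t}$. Then
\[
\E\big[U_t^x\,(e^{|\langle f\rangle|}-1)\big]\le C_{x,M}\,e^{-j/2}e^{-2t}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $s'=s+\frac12e^{-s/2}$. By \eqref{e:mom}, $|Y_{s'}-Y_s|\le3$ outside an event of probability $\eps_s$. By H\"older's inequality we may therefore replace $Y_t-Y_s$ by $Y_t-Y_{s'}$ on both sides. The latter is a function of the points outside $D_{s'}$, by Proposition \ref{p:gin}(i). The gap between $\partial D_s$ and $\partial D_{s'}$ is at least $\frac12e^{s/2}$, so the mixing coefficient $\alpha$ in Proposition \ref{p:gin}(iii) is at most $\eps_s$. We conclude by Davydov's inequality $|\Cov(V,V')|\le C\alpha^{1/2}\|V\|_4\|V'\|_4$ and \eqref{e:one}.

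(ii) Let $\vartheta_i$ be a cut-off equal to $1$ on $D_{t-i-1}$ and to $0$ outside $D_{t-i}$, with gradient $O(e^{i-t})$. Put $g_j=f$, and $g_i=\vartheta_i(f-f(0))$ for $i>j$. With $i_*=j\vee(\lfloor t\rfloor-3)$, write
\[
f=\sum_{i=j}^{i_*}f_i,\qquad f_i=g_i-g_{i+1}\ \ (i<i_*),\qquad f_{i_*}=g_{i_*}.
\]
Then $V_i=|\langle f_i\rangle|$ is sub-Gaussian of size $e^{-i}$. By considering the largest $i$ with $V_i>e^{-i/2}$, if there is one, we find
\[
e^{|\langle f\rangle|}-1\le Ce^{-j/2}+C\sum_iJ_i,\qquad J_i:=\1\{V_i>e^{-i/2}\}\exp\Big(\sum_{l\le i}V_l\Big).
\]
Here $\|J_i\|_{16}\le C\exp(-ce^i)$. For $i<i_*$ the functions $f_l$, $l\le i$, are constant on $D_{t-i-2}$, so $J_i$ is a function of the points outside that disc. Since $U_t^x\le U^x_se^{2|Y_t-Y_s|}$, part (i) with $s=t-i-4$ gives
\[
\E[U_t^xJ_i]\le Ce^{-2t}e^{Ci}\exp(-ce^i).
\]
For $i=i_*$ the same bound follows from Cauchy--Schwarz, as $t\le i_*+4$. Sum over $i$.
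\end{proof}

\subsection{The two-point function}

\begin{lem}\label{l:two}
Let $P(w)=\pp[\B_t^x(0)\cap\B_t^x(w)]$. For $t\ge3$, $R\ge e^3$ and $M\ge1$,
\[
\int_{R\le|w|\le e^t/R}P(w)\,d^2w\le\frac{C_xe^{-2t}}{\sqrt{\log R}},\qquad
\int_{|w|\le Me^t}P(w)\,d^2w\le C_{x,M}e^{-2t}.
\]
\end{lem}

\begin{proof}
Suppose that $|w|=e^{s+1}$ with $0\le s\le t-3$. Then $D(w,e^s)\subset D_{s+2}\setminus D_{s+1/2}$. By the symmetry exchanging $0$ and $w$, we may assume $Y_s(0)\le Y_s(w)$ at the cost of a factor $2$. Apply Lemma \ref{l:ballot}(i) from time $s+2$, with $\xi=(x+Y_{s+2}(0))_+$ and with $F$ the indicator of
\[
\B^x_{s+2}(0)\cap\B_s^x(w)\cap\{Y_s(0)\le Y_s(w)\}.
\]
Put $\Delta=Y_{s+2}(0)-Y_s(0)$. The ordering gives
\[
F(1+\xi)e^\xi\le CFe^{3\xi/2}\le C\,U_s^x(0)\,U_s^x(w)\,e^{2|\Delta|}.
\]
The right side has $L^2$ norm at most $Ce^{Cs}$. Its mean is at most $Ce^{-4s}$: use Lemma \ref{l:dec}(i) with $J=U^x_s(w)$, and then Lemma \ref{l:dec}(ii) centered at $w$, with $j=-3$ and $f$ the test function of $2\Delta$. Therefore
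\[
P(w)\le C_xe^{-2t}\,|w|^{-2}\,(1+s\wedge(t-s))^{-3/2}.
\]
For $|w|<e$ we have $P(w)\le C_xe^{-2t}$. For $|w|>e^{t-2}$, Proposition \ref{p:gin}(iii) applied to the two events $\B^x_{t-3}$ gives $P(w)\le C_xe^{-4t}$. Integrating these bounds proves the lemma.
\end{proof}

\subsection{The global barrier}\label{s:global}

From now through Section \ref{s:gin}, $X=G$. Fix a closed disc $K\subset\dd$ and an integer $j_0$ with $e^{10-j_0}<\operatorname{dist}(K,\partial\dd)$, and set
\[
n:=\tfrac12\log N-j_0,\qquad \G_A:=\{H_u(z)\le A\text{ for all }z\in\sqrt NK,\ 0\le u\le n\}.
\]
By Proposition \ref{p:gin}(v), the mean of a bounded function of the points within distance $e^{n+5}$ of $\sqrt NK$ can be computed for $\Z$, with an exponentially small error. We do this without comment.

\begin{lem}\label{l:global}
We have $\lim_{A\to\infty}\liminf_{N\to\infty}\pp[\G_A]=1$.
\end{lem}

\begin{proof}
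Let $K_u$ be the $e^u$-neighborhood of $\sqrt NK$. Let $\mathcal T$ be the event that $H_u\le A/2$ on $K_n$ for all $n-5\le u\le n$. By Lemma \ref{l:macro} its probability is close to $1$ for large $A$. For integers $k\ge0$, let $\mathcal E_k$ be the event that $\mathcal T$ holds and $H_u\le A$ on $K_k$ for all $k\le u\le n$. Then $\mathcal E_{\lfloor n\rfloor-2}=\mathcal T$ and $\mathcal E_0\subset\G_A$.

Fix $k\le n-3$ and put $s=k+2$. Write $\Av_z$ for the average over $D(z,e^k)$, and define
\[
V(w):=Y_s(w)-Y_k(w)+\sup\big\{H_u(z)-\Av_zH_k:\ |z-w|\le e^k,\ k\le u\le k+1\big\}.
\]
Up to a bounded constant, $H_u(z)-\Av_zH_k$ is a difference of two radial averages of $H$. So it equals $\langle f\rangle$ for a radial Lipschitz $f$ vanishing outside $D(z,e^{k+1})$. Hence $V(w)$ depends only on the points in $D(w,e^s)$. For $\Z$ it is sub-Gaussian of size $1$, by the chaining used for \eqref{e:chain}. Let $\xi(w)=(V(w)+1)_+$.

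On $\mathcal E_{k+1}\setminus\mathcal E_k$ there are $z\in K_k$ and $u\in[k,k+1]$ with $H_u(z)>A$. By \eqref{e:jensen}, $\Av_z(H_s+V)\ge H_u(z)>A$. Also $H_s\le A$ on $D(z,e^k)\subset K_{k+1}$. Thus
\[
1\le\Av_z(H_s+V+1-A)_+\le\Av_z\big(\xi\,\1\{H_s+\xi\ge A\}\big).
\]
At a point where the last indicator is $1$, the path $\xi_u=\xi+Y_u-Y_s=\xi+H_s-H_u$ is nonnegative on $[s,n]$, and $\xi_n\ge A/2$. Hence $\int_{K_n}\xi\,\1_{\A_n}\1\{\xi_n\ge A/2\}\,d^2w\ge\pi e^{2k}$. Markov's inequality and Lemma \ref{l:ballot}(i) with $F=\xi$ give
\[
\pp[\mathcal E_{k+1}\setminus\mathcal E_k]\le Ce^{-3A/8}\,(1+k\wedge(n-k))^{-3/2}+Ce^{-cN}.
\]
Summing over $k$ completes the proof.
\end{proof}

On $\G_A$ we have $H\le A+2$ on $\sqrt NK$, and $H(z)\ge-L$ implies $\B_n^{A+L}(z)$. By \eqref{e:one}, the area of $\{H\ge-L\}\cap\sqrt NK$ therefore has mean at most $C_A(1+L)e^L$ on $\G_A$. Fix $p>1$. It follows that $\int_{\sqrt NK}e^{pH}$ is tight, and that
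\begin{equation}\label{e:low}
\mathrm{Low}_L:=\int_{\sqrt NK}e^{pH}\1\{H\le-L\}\,d^2z\longrightarrow0
\end{equation}
in probability as $N\to\infty$ and then $L\to\infty$. In addition, Lemma \ref{l:two} shows that
\begin{equation}\label{e:vol}
\mathcal V_x:=\int_{\sqrt NK}\1_{\B_n^x(z)}\,d^2z\qquad\text{satisfies}\qquad\sup_N\E\mathcal V_x^2<\infty .
\end{equation}

\subsection{The Gaussian counterpart}

Let $\G_A^\infty$ be the event that $\hh_u\le A$ on $K$ for all $u\ge j_0$. By Lemmas \ref{l:macro} and \ref{l:global}, its probability tends to $1$ as $A\to\infty$. On $K$ define the truncated derivative measure
\[
\overline\W_j(d\zeta):=(1+A-\hh_j(\zeta))\,e^{\hh_j(\zeta)+2j}\,\1\{\hh_u(\zeta)\le A\text{ for }j_0\le u\le j\}\,d^2\zeta .
\]

\begin{lem}\label{l:gauss}
Fix $A$. The density of $\overline\W_j$ has bounded mean, and without its first factor the mean is $O(j^{-1/2})$. Moreover,
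\[
\sup_j\E\overline\W_j(K)^2<\infty,\qquad
\lim_{\delta\to0}\limsup_{j\to\infty}\E\,\overline\W_j^{\otimes2}\{|\zeta-\zeta'|\le\delta\}=0 .
\]
\end{lem}

\begin{proof}
The process $u\mapsto\hh_u(\zeta)$ is a Brownian motion with variance $4$ per unit time and drift $-4$. The weight $e^{\hh_u+2u}$ removes the drift. So the density is a supermartingale in $j$, and the second claim follows from the reflection principle.

Let $|\zeta-\zeta'|=e^{-k}$ with $j_0+1\le k\le j-1$. Drop the constraints for $u\in(k-1,k+1)$, and condition on the field outside the two discs of radius $e^{-k-1}$ about $\zeta$ and $\zeta'$. By the Markov property of $h$, the two Brownian motions continue independently after time $k+1$. Order the two points by the value of $\hh_{k+1}$, as in Lemma \ref{l:two}. The product of the two densities then has mean at most
\[
Ce^{4k}\,\E\big[e^{\frac32\hh_{k+1}(\zeta)};\ \hh_u(\zeta)\le A\text{ for }j_0\le u\le k-1\big]\le Ce^{2k}k^{-3/2}.
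\]
In the same way the mean is bounded for $k<j_0+1$. By Cauchy--Schwarz it is $O(e^{2j}j^{-3/2})$ for $k>j-1$. Integrate over $\zeta$ and $\zeta'$.
\end{proof}

In particular $\overline\W_j\to\mu'$ inside $K$ on $\G_A^\infty$. The first moment bound then shows that $\mu'$ almost surely gives no mass to a fixed compact Lebesgue-null set.

\section{Convergence for the Ginibre ensemble}\label{s:gin}

\begin{thm}\label{t:gin}
For $p>1$ there is $k_p\in(0,\infty)$ with the following property. Let $Q_1,\dots,Q_m$ be disjoint squares with closures in $\dd$. Let $(\mathcal N_i)$ be any subsequential limit of $(\int_{\sqrt NQ_i}e^{pH}d^2z)_i$, taken jointly with the linear statistics. Then, for $\theta_i>0$,
\[
\mathcal L(\theta):=\E\big[e^{-\sum\theta_i\mathcal N_i}\,\big|\,\mathcal H\big]=\exp\Big(-k_p\sum_i\theta_i^{1/p}\mu'(Q_i)\Big).
\]
\end{thm}

\begin{proof}
Choose $K$ with all the squares in its interior. Put
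\[
\Xi_i=\theta_i\int_{\sqrt NQ_i}e^{pH}d^2z,\qquad \Xi=\sum_i\Xi_i,\qquad b=p^{-1}\log\theta_1 .
\]
Let $\Psi$ be a Lipschitz function of finitely many centered linear statistics, with $|\Psi|\le1$. We shall compute $\E[\Psi\Xi_1e^{-\Xi}]$. We use parameters which tend to infinity in the order $N,j,\tau,R,L,A$, with $j$ and $\tau$ integers. Set $t=\frac12\log N-j$ and $x=3L$. Integrals in $z$ are over $\sqrt NQ_1$.

\medskip\noindent\emph{Step 1: inserting the barrier.}
Let $0\le q(v)\le e^{pv}$ be a Lipschitz function, equal to $e^{pv}$ on $[-L,L]$ and supported in $[-L-1,L+1]$. Define
\[
I(z):=\1\{H_u(z)\le A\text{ for }t\le u\le n\},\qquad
\varpi(z):=q(H(z)+b)\,\1_{\B_t^x(z)}\,I(z).
\]
By \eqref{e:jensen}, for large $L$ both indicators equal $1$ on $\G_A$ wherever $q(H+b)\ne0$, and we always have
\begin{equation}\label{e:root}
\varpi(z)\le C_L\1_{\B_n^x(z)} .
\end{equation}
Also $0\le\int\varpi\le\Xi_1$ and $\Xi_1e^{-\Xi}\le1$. By Lemma \ref{l:global} and \eqref{e:low}, we may replace $\E[\Psi\Xi_1e^{-\Xi}]$ by $\int\E[\varpi(z)\Psi e^{-\Xi}]\,d^2z$, with an error that vanishes as $L,A\to\infty$.

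\medskip\noindent\emph{Step 2: isolating the cluster of $z$.}
Write $\Xi=\Xi^{\rm near}(z)+\Xi^{\rm mid}(z)+\Xi^{\rm far}(z)$, according as the integration variable is at distance less than $R$, between $R$ and $e^n/R$, or more than $e^n/R$ from $z$. For any $A',L'$ we have, on $\G_{A'}$,
\[
\Xi^{\rm mid}(z)\le C\,\mathrm{Low}_{L'}+C_{A'}\int_{R\le|w-z|\le e^n/R}\1_{\B_n^{A'+L'}(w)}\,d^2w .
\]
By \eqref{e:root} and Lemma \ref{l:two}, deleting $\Xi^{\rm mid}$ costs at most
\[
C_L\,\E\big[\mathcal V_x(\1_{\G_{A'}^c}+1\wedge\mathrm{Low}_{L'})\big]+C_{L,A',L'}(\log R)^{-1/2}.
\]
By \eqref{e:vol}, the first term is as small as we like for large $A',L'$. So the cost vanishes as $R\to\infty$.

Next we make $\Xi^{\rm near}$ local. Points $z$ within distance $R$ of $\partial(\sqrt NQ_1)$ contribute $o(1)$, by \eqref{e:one}. Let $\omega_u(w)=S_u(z+w)-S_u(z)$ for $|w|\le R$. By \eqref{e:jensen} and Lemma \ref{l:macro},
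\[
H(z+w)-H(z)-\omega_n(w)=H_n(z+w)-H_n(z)\longrightarrow0
\]
in probability, uniformly in $z$ and $w$. By \eqref{e:vol} this difference can be ignored. For integers $u\ge\tau$, let $E_u$ be the event that $|\omega_{u'}(w)-\omega_u(w)|>e^{-u/6}$ for some $|w|\le R$ and $u'\in[u,u+1]$. It depends on the points in $D(z,e^{u+2})$, and $\pp[E_u]\le2\exp(-c_Re^{u/3})$ by \eqref{e:chain}. By \eqref{e:one}, the total contribution of these events vanishes as $\tau\to\infty$. We may therefore replace $\Xi^{\rm near}(z)$ by
\[
e^{p(H(z)+b)}\,\Omega(z),\qquad\Omega(z):=\int_{|w|\le R}e^{p\omega_\tau(w)}\,d^2w .
\]
Here and below we use that $y\mapsto\exp(-ae^y)$ is $1$-Lipschitz for every $a\ge0$. Put $\Theta_z(v)=q(v)\exp(-e^{pv}\Omega(z))$. We have arrived at
\begin{equation}\label{e:s2}
\int\E\Big[\Theta_z(H(z)+b)\,\1_{\B_t^x(z)}\,I(z)\,\Psi e^{-\Xi^{\rm far}(z)}\Big]\,d^2z ,
\end{equation}
and all errors so far are uniform in $j$ and $\Psi$.

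\medskip\noindent\emph{Step 3: factorization.}
Let $\vartheta$ be a cut-off equal to $1$ on $D(z,e^t)$ and to $0$ outside $D(z,e^{t+1})$, with gradient $O(e^{-t})$. The statistics entering $\Psi$, and the values $H(w)$ entering $\Xi^{\rm far}(z)$, have the form $\sum_\lambda f(\lambda)+\text{const}$. Subtract from each the correction $\langle\vartheta(f-f(z))\rangle$. This turns $\Psi e^{-\Xi^{\rm far}(z)}$ into a function $J(z)$ of the points outside $D(z,e^t)$.

The test functions of the corrections have gradient at most $C_{R,\Psi}e^{-n}$; for $H(w)$ this holds whenever $|w-z|\ge e^n/(2R)$. The correction to $H(w)$ is harmonic in $w$ and vanishes at infinity. So its supremum over $|w-z|\ge e^n/R$ is at most three times its mean modulus on the circle $|w-z|=e^n/(2R)$. By \eqref{e:root} and Lemma \ref{l:dec}(ii), passing to $J(z)$ changes \eqref{e:s2} by $O(e^{-j/2})$.

Let $t'=t-e^{-t/2}$. By \eqref{e:chain}, $Y(z)$ oscillates by at most $N^{-1/10}$ on $[t',t]$, outside an event of probability $o(1/N)$. Also $Y_t(z)\ge-x+1$ when $q(H(z)+b)I(z)\neq0$. Since $\Theta_z$ is uniformly Lipschitz, the expectation in \eqref{e:s2} has become
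\[
\E\Big[\Theta_z\big(H_t(z)+b+Y_{t'}(z)\big)\,\1_{\B^x_{t'}(z)}\,I(z)J(z)\Big]+o(1/N).
\]
The objects $\Omega$, $Y_{t'}$, $\B_{t'}^x$ depend on the points in $D(z,e^{t'})$. The objects $H_t$, $I$, $J$ depend on the points outside $D(z,e^t)$, because the total number of points is $N$. The gap between the two regions is of order $N^{1/4}$. Discard the negligible event $|H_t(z)|>N$, round $H_t(z)$ to a multiple of $N^{-2}$, and apply Proposition \ref{p:gin}(iii) for each of the $O(N^3)$ possible values. The expectation equals
\[
\E\big[\Lambda_N(H_t(z)+b)\,I(z)J(z)\big]+o(1/N),\qquad
\Lambda_N(y):=\E\big[\Theta_0(y+Y_{t'});\B_{t'}^x\big],
\]
where $\Lambda_N$ is computed for $\Z$.

By \eqref{e:one}, the functions $e^{2t}\Lambda_N$ are uniformly bounded and uniformly Lipschitz. As a function of $(v,\Omega)$, $\Theta_0$ is continuous with compact support in $\mathbb R\times[0,\infty]$. Approximating it by sums of products and using Lemma \ref{l:ballot}(ii), we obtain, locally uniformly,
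\[
e^{2t}\Lambda_N(y)\longrightarrow\Lambda(y):=\int(x+v-y)_+\,e^{y-v}\,\nu_x(\Theta_0(v))\,dv .
\]

\medskip\noindent\emph{Step 4: passing to the limit.}
Let $\W_{N,j}$ be the measure on $Q_1$ with density $N\Lambda_N(H_t(z)+b)I(z)$ at $\zeta=z/\sqrt N$. This density is at most $C_Le^{2j}$. By Lemma \ref{l:macro}, $\W_{N,j}$ converges, jointly with the other variables, to
\[
\W_j(d\zeta)=e^{2j}\Lambda(\hh_j(\zeta)+b)\,\1\{\hh_u(\zeta)\le A\text{ for }j_0\le u\le j\}\,d^2\zeta .
\]
We have $\W_j\le C\overline\W_j$, with $C$ independent of $j,\tau,R$.

We now restore $\Psi e^{-\Xi}$ in place of $J(z)$. The corrections of Step 3 are sub-Gaussian of size $e^{-j}$. Undoing them costs $O(e^{-j/2}\E\W_{N,j}(Q_1)+e^{2j}\exp(-ce^j))$. Replacing $\Xi^{\rm far}(z)$ by $\Xi$ then costs at most
\[
\E\min\Big\{\W_{N,j}(Q_1),\ \Xi\,\sup_\zeta\W_{N,j}\big(D(\zeta,1/R)\big)\Big\}.
\]
By Lemma \ref{l:gauss} and the tightness of $\Xi$, this vanishes as $N,j,R\to\infty$, uniformly in $\tau$. Altogether, in the subsequential limit,
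\begin{equation}\label{e:mecke}
\limsup_{j\to\infty}\Big|\E\big[\Psi\,\big(-\theta_1\partial_{\theta_1}\mathcal L-\W_j(Q_1)\mathcal L\big)\big]\Big|\le\mathrm{err}(A,L,R,\tau).
\end{equation}
The right side does not depend on $\Psi$, and it vanishes in the iterated limit $\tau,R,L,A\to\infty$. As $\W_j(Q_1)$ is bounded in $L^2$, \eqref{e:mecke} extends to all $\mathcal H$-measurable $\Psi$ with $|\Psi|\le1$.

For $y\le A+b$ the positive part in the definition of $\Lambda$ is inactive. Thus
\[
\Lambda(y)=e^y(k'-ky),\qquad k=k(L,R,\tau):=\int e^{-v}\nu_{3L}(\Theta_0(v))\,dv,
\]
for a constant $k'$. The number $k$ depends only on $L,R,\tau$ and $p$. By Lemma \ref{l:gauss}, $\W_j(Q_1)\to ke^b\mu'(Q_1)$ in $L^1$ on $\G_A^\infty$. Choosing for $\Psi$ a sign times $\1_{\G_A^\infty}$, we conclude that
\[
\E\Big[\big|\theta_1\partial_{\theta_1}\mathcal L+k\,\theta_1^{1/p}\mu'(Q_1)\mathcal L\big|;\ \G_A^\infty\Big]\le\mathrm{err}(A,L,R,\tau).
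\]
Let $k_*=\limsup_L\limsup_R\limsup_\tau k$. Since $\mu'(Q_1)\mathcal L>0$, the last bound forces $k_*<\infty$. Letting $k\to k_*$ and then $A\to\infty$ gives
\[
\partial_{\theta_1}\mathcal L=-k_*\theta_1^{1/p-1}\mu'(Q_1)\,\mathcal L\qquad\text{almost surely}.
\]
The same equation holds for each $\theta_i$, and $\mathcal L(0+)=1$. Integration proves the formula with $k_p=pk_*$.

It remains to show that $k_*>0$. For a large fixed $x$, the area of $\{z\in\sqrt NQ_1:\B_n^x(z)\text{ holds}\}$ has mean bounded below, by Lemma \ref{l:ballot}(ii), and bounded second moment, by \eqref{e:vol}. By the Paley--Zygmund inequality it exceeds $c$ with probability at least $c$. On this set $H\ge H_n-x$, and $\sup_{\sqrt NK}|H_n|$ is tight. Hence $\mathcal N_1$ is not almost surely zero, and so $k_*>0$.
\end{proof}

\section{Comparison with the Ginibre ensemble}\label{s:comp}

Let $\mathcal X$ be the family of random matrices with independent entries, each distributed either as $N^{-1/2}\chi$ or as an entry of $G$. We write $\partial_{ab},\bar\partial_{ab}$ for the Wirtinger derivatives in the $(a,b)$ entry.

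\begin{defn}
A smooth function $F=F_N$ of an $N\times N$ matrix is \emph{tame} if $F(UXU^*)=F(X)$ for all unitary $U$, and if its partial derivatives of orders $0$ to $20$ satisfy two bounds. First, they are at most $(N+\|X\|)^C$ everywhere. Second, uniformly over $X\in\mathcal X$, their supremum over all matrices obtained from $X$ by multiplying up to ten entries by numbers in $[0,1]$ is $\prec N^{1/10}$.
\end{defn}

Define $T=(T_1,T_2)$ by
\[
T_1(X)=\Tr XX^*-N,\qquad T_2(X)=\Tr(XX^*)^2-2N-4T_1(X).
\]
For $\kappa>-1$, let $w_\kappa$ be the density of the Gaussian law $\mathcal N(0,1+\kappa)\otimes\mathcal N(\kappa,2)$ with respect to $\mathcal N(0,1)\otimes\mathcal N(0,2)$.

\begin{thm}\label{t:comp}
Let $X$ be a complex i.i.d.\ matrix with $\kappa>-1$. For tame $F$ and $\varphi\in C_c^\infty(\mathbb R^2)$,
\[
\E\big[F(X)\,\varphi(T(X))\big]=\E\big[F(G)\,(\varphi w_\kappa)(T(G))\big]+O(N^{-1/3}).
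\]
\end{thm}

For $s\in[0,1]$ let $\E_s$ refer to the i.i.d.\ matrix each of whose entries is drawn from $X$ with probability $s$ and from $G$ otherwise. Its fourth cumulant is $s\kappa$. Put $v=1+s\kappa$ and
\[
\Lap=\frac1{N^2}\sum_{a,b}\partial_{ab}\bar\partial_{ab},\qquad
\Dil=\frac1{2N}\sum_{a,b}\big(X_{ab}\partial_{ab}+\bar X_{ab}\bar\partial_{ab}\big).
\]
We write $\approx$ for equality up to $O(N^{-1/3})$, uniformly in $s$.

\begin{lem}\label{l:id}
For $\kappa\ge-1$ and tame $F$,
\begin{gather}
\frac d{ds}\E_sF\approx\frac\kappa2\,\E_s\big[\Lap^2F+(T_2-s\kappa)F\big],\label{e:id1}\\
\E_s[T_1F]\approx v\,\E_s\Lap F,\qquad\E_s\Dil F\approx\E_s\Lap F.\label{e:id2}
\end{gather}
The relations \eqref{e:id2} also hold with $\Lap F$ in place of $F$. Moreover $\E_s|T|^2\le C$.
\end{lem}

\begin{proof}
We use at most ten derivatives of $F$, and $\Lap$ preserves conjugation invariance. So the proof applies to $\Lap F$ as well. Write $O_*(N^{-a})$ for $O(N^{-a+1/9})$, and $X^{ab}$ for $X$ with its $(a,b)$ entry set to zero. The two entry laws agree to second order. By Taylor's formula, changing the law of one entry changes the mean of a derivative of $F$ by $O_*(N^{-3/2})$.

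\medskip\noindent\emph{Unbalanced derivatives.}
Let $a\ne b$ and $\mathfrak d=\partial_{ab}^k\bar\partial_{ab}^l$, with $k\ne l$ and $k+l\le4$. We claim that
\begin{equation}\label{e:odd}
\E\,\mathfrak dF(X^{ab})=O_*(N^{-1}),\qquad X\in\mathcal X .
\end{equation}
Conjugate by the diagonal unitary with $e^{i\theta}$ in position $a$ and $1$ elsewhere. This multiplies $\mathfrak dF(X^{ab})$ by $e^{i(l-k)\theta}$. So the mean is zero if row $a$ and column $a$ are Gaussian.

Make these at most $2N$ entries Gaussian, one at a time. Changing an entry $e$ contributes $O_*(N^{-2})$, plus a bounded number of terms $CN^{-3/2}\,\E\,\mathfrak d'\mathfrak dF$. Here $\mathfrak d'$ is a third order derivative in the entry $e$, and the entries $e$ and $(a,b)$ are set to zero. The single case $e=(b,a)$ gives $O_*(N^{-3/2})$. In every other case $e$ does not involve the index $b$. So $\mathfrak d'\mathfrak dF$ still acquires a nontrivial phase under the rotation in position $b$, and its mean vanishes once row $b$ and column $b$ are made Gaussian. That mean is therefore $O_*(N\cdot N^{-3/2})$. The total is $O_*(N\cdot N^{-3/2}\cdot N^{-1/2})$, which proves \eqref{e:odd}.

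\medskip\noindent\emph{Proof of \eqref{e:id2}.}
In $\E_s[T_1F]=\sum_{a,b}\E_s[(|X_{ab}|^2-N^{-1})F]$, expand $F$ to second order in $X_{ab}$. The constant term vanishes. The diagonal entries and the remainders contribute $O_*(N^{-1/2})$ in total, and so do the unbalanced terms, by \eqref{e:odd}. What is left is $vN^{-2}\sum\E_s\partial_{ab}\bar\partial_{ab}F(X^{ab})\approx v\E_s\Lap F$. The second relation follows from $\E_s[X_{ab}\partial_{ab}F]=N^{-1}\E_s\partial_{ab}\bar\partial_{ab}F+O_*(N^{-3/2})$ and its conjugate analogue.

\medskip\noindent\emph{Proof of \eqref{e:id1}.}
The derivative $\frac d{ds}\E_sF$ is the sum over $(a,b)$ of the effect of changing that entry from Gaussian to $N^{-1/2}\chi$. Expand to fourth order. Orders up to two cancel. The diagonal entries, the remainders and the unbalanced terms again contribute $O_*(N^{-1/2})$. By permutation symmetry,
\begin{equation}\label{e:four}
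\frac d{ds}\E_sF\approx\frac\kappa4\,\E_s\,\partial_{12}^2\bar\partial_{12}^2F .
\end{equation}
Make the first four rows and columns Gaussian. This changes the mean of any fourth derivative by $O_*(N^{-1/2})$. The new law is invariant under conjugation by $U(2)\times U(2)$, acting on the coordinates $\{1,3\}$ and $\{2,4\}$. For row indices in $\{1,3\}$ and column indices in $\{2,4\}$, Schur--Weyl duality and the symmetry of partial derivatives give
\begin{align*}
\E\,\partial_{ab}\partial_{cd}\bar\partial_{a'b'}\bar\partial_{c'd'}F
={}&\alpha\,(\delta_{aa'}\delta_{cc'}\delta_{bb'}\delta_{dd'}+\delta_{ac'}\delta_{ca'}\delta_{bd'}\delta_{db'})\\
&+\beta\,(\delta_{ac'}\delta_{ca'}\delta_{bb'}\delta_{dd'}+\delta_{aa'}\delta_{cc'}\delta_{bd'}\delta_{db'})
\end{align*}
for some numbers $\alpha,\beta$. Consequently
\[
\E_s\partial_{12}^2\bar\partial_{12}^2F\approx2\alpha+2\beta,\qquad
\alpha\approx\E_s\partial_{12}\partial_{34}\bar\partial_{12}\bar\partial_{34}F\approx\E_s\Lap^2F,\qquad
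\beta\approx\E_s\partial_{12}\partial_{34}\bar\partial_{32}\bar\partial_{14}F .
\]
To identify $\beta$, let $\mathcal C=\sum_{a\ne c,\,b\ne d}\bar X_{ab}\bar X_{cd}X_{cb}X_{ad}$. In each term of $\E_s[\mathcal CF]$, expand $F$ to fourth order in the four distinct entries. Since $\E\chi=\E\chi^2=0$, the term equals $N^{-4}\E_s\partial_{ab}\partial_{cd}\bar\partial_{cb}\bar\partial_{ad}F+O_*(N^{-9/2})$. Hence $\beta\approx\E_s[\mathcal CF]$.

If $r_a$ and $c_b$ are the squared norms of the rows and columns, then
\[
T_2-\mathcal C=\sum_a(r_a-1)^2+\sum_b(c_b-1)^2-\sum_{a,b}|X_{ab}|^4 .
\]
This has mean $2v-(v+1)=s\kappa$ and variance $O(1/N)$. So $\beta\approx\E_s[(T_2-s\kappa)F]$, and \eqref{e:id1} follows from \eqref{e:four}. Finally, $\E_sT_1^2=v$ and $\E_s|\mathcal C|^2\to2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:comp}]
We have $T_1\prec1$. As $\|X\|\prec1$, all derivatives of $T$ of positive order are $\prec1$. So multiplication by $T_1$, or by a $C_c^\infty$ function of $T$, preserves tameness. Note that $\Lap(T_1F)=T_1\Lap F+F+\frac2N\Dil F$. Using \eqref{e:id2} twice gives
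\[
\E_s[T_1^2F]\approx v^2\,\E_s\Lap^2F+v\,\E_sF .
\]
Since $v$ is bounded away from zero, \eqref{e:id1} becomes
\[
\frac d{ds}\E_sF\approx\frac\kappa2\,\E_s\Big[F\Big(\frac{T_1^2-v}{v^2}+T_2-s\kappa\Big)\Big]=\E_s\big[F\,\partial_s\log w_{s\kappa}(T)\big].
\]
It follows that $\frac d{ds}\E_s[F\cdot(\varphi w_\kappa/w_{s\kappa})(T)]\approx0$. Integrate over $s\in[0,1]$.
\end{proof}

\section{Proofs of the main results}\label{s:end}

Fix $\gamma>\gamma_c$, put $p=\gamma/\gamma_c$, and write $\M_N=\M_N^\gamma$.

\subsection{Submicroscopic regularization}

Let $s_i(\zeta)$ be the singular values of $X-\zeta$, and set
\[
\Phi^\eta(\zeta):=\frac12\sum_i\log(s_i(\zeta)^2+\eta^2)+\frac N2(1-|\zeta|^2).
\]
Let $\M_{N,\eta}$ be defined like $\M_N$, with $\Phi^\eta$ in place of $\Phi_N$. By the Cauchy--Binet formula, $\prod_i(s_i^2+\eta^2)$ is a sum of squared moduli of polynomials in $\zeta$. Thus $\Phi^\eta+\frac N2|\zeta|^2$ is subharmonic, and Jensen's inequality yields, for $\eta\ge0$ and $\lambda>0$,
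\begin{equation}\label{e:sub}
e^{\lambda\Phi^\eta(\zeta)}\le\lambda N\int_{D(\zeta,(\lambda N)^{-1/2})}e^{\lambda\Phi^\eta}\,d^2\zeta' .
\end{equation}

We quote two estimates, both uniform for $\zeta$ in a compact subset of $\dd$. Let $\mathcal R(\zeta,\eta)$ be the resolvent at $i\eta$ of the Hermitization $\left(\begin{smallmatrix}0&X-\zeta\\X^*-\bar\zeta&0\end{smallmatrix}\right)$. For $X\in\mathcal X$, the local law \cite[Theorem 5.2]{AEK} shows that its entries are $\prec1$ when $N^{-1+\epsilon}\le\eta\le1$. The function $\eta\mapsto\eta(1\vee\max_{x,y}|\mathcal R_{xy}|)$ is nondecreasing \cite[Lemma 2.1]{BKY}. With a net argument in $\zeta$, this gives, for fixed $\delta\ge0$,
\begin{equation}\label{e:ll}
\sup_\zeta\ \sup_{\eta\ge N^{-1-\delta}/2}\ \max_{x,y}|\mathcal R_{xy}(\zeta,\eta)|\prec N^\delta .
\end{equation}
Second, \cite[Lemma 4.1]{CL} gives, for every complex i.i.d.\ matrix,
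\begin{equation}\label{e:cl}
\E\big[e^{\gamma_c\Phi^{1/N}(\zeta)};\ \Phi^{1/N}(\zeta)\le11\log N\big]\le N^{1+o(1)},\qquad
\pp\big[\Phi^{1/N}(\zeta)>\tfrac{21}2\log N\big]\le CN^{-100}.
\end{equation}

\begin{lem}\label{l:reg}
Let $\delta=1/200$, $\eta=N^{-1-\delta}$ and $0\le\phi\in C_c(\dd)$. Then $F^\phi:=e^{-\M_{N,\eta}(\phi)}$ is tame, and $F^\phi-e^{-\M_N(\phi)}\to0$ in probability for every complex i.i.d.\ matrix.
\end{lem}

\begin{proof}
A derivative of $\Phi^\eta$ of order $k\ge1$ is a bounded linear combination of products of $k$ entries of $\mathcal R$. Let $\mathfrak g\ge1$ bound these entries on the support of $\phi$. A derivative of $\M_{N,\eta}(\phi)$ of order $k$ is then at most $C\mathfrak g^k\M_{N,\eta}(\phi)$, and so a derivative of $F^\phi$ of order $k$ is at most $C\mathfrak g^k$. We can always take $\mathfrak g\le1/\eta$. By \eqref{e:ll} we can take $\mathfrak g\prec N^\delta$, and by the resolvent identity this bound survives the modification of ten entries. This proves tameness.

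The second claim uses an observation from \cite[Lemma 2.10]{CL}. If $\min_is_i(\zeta)\ge N^{-1-\delta/2}$, then by \eqref{e:ll}, uniformly in $\zeta$,
\[
0\le\Phi^\eta-\Phi_N\le N^{-\delta}\sum_i\frac{N^{-2}}{s_i^2+N^{-2}}\prec N^{-\delta}.
\]
Otherwise, comparing the terms with the smallest singular value gives $\Phi^\eta\le\Phi^{1/N}-\frac\delta2\log N+1$. Hence, with probability tending to $1$,
\[
\M_N(\phi)\le\M_{N,\eta}(\phi)\le(1+o(1))\M_N(\phi)+CN^{-\gamma\delta/2}\M_{N,1/N}(\phi).
\]
Let $\mathcal I=N\int e^{\gamma_c(\Phi^{1/N}-m_N)}$, the integral being over a compact neighborhood of the support of $\phi$. Since $\Phi^{1/N}$ is $CN^2$-Lipschitz, \eqref{e:cl} and a net argument show that $\pp[\mathcal I>N^\epsilon]\to0$ for each $\epsilon>0$. By \eqref{e:sub}, $e^{\gamma_c(\Phi^{1/N}-m_N)}\le C\mathcal I$ on the support of $\phi$. So $\M_{N,1/N}(\phi)\le C\mathcal I^p$, which completes the proof.
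\end{proof}

\subsection{The two traces}

\begin{lem}\label{l:traces}
The vector $T(G)$ converges, jointly with the linear statistics, to a vector $T$ with law $\mathcal N(0,1)\otimes\mathcal N(0,2)$, and
\begin{equation}\label{e:hdec}
h=h^\perp+\frac{T_1}2(1-|\zeta|^2)-\frac{T_2}4(1-|\zeta|^2)^2,
\end{equation}
where $h^\perp$ is a centered Gaussian field independent of $T$. There is $c_\gamma\in(0,\infty)$ such that, for $X=G$, $0\le\phi\in C_c(\dd)$ and bounded continuous $\varphi$,
\[
\E\big[e^{-\M_N(\phi)}\varphi(T(G))\big]\longrightarrow\E\big[e^{-c_\gamma\mu'(\phi^{1/p})}\varphi(T)\big].
\]
\end{lem}

\begin{proof}
Traces of powers of $GG^*$ are asymptotically jointly Gaussian \cite{BS}. The limiting mean and covariance of $T(G)$ are those of $(T_1,\mathcal C)$ in the proof of Lemma \ref{l:id}, and these two variables are uncorrelated.

Use the Schur form $G=U(\Sigma+R)U^*$. For any rule that orders the eigenvalues on the diagonal of $\Sigma$, the strictly upper triangular part $R$ is independent of $\Sigma$ and has independent Gaussian entries of variance $1/N$. By the circular law, we can choose the order and a deterministic diagonal matrix $\Sigma'$ with $\|\Sigma'\|\le1$ so that $N^{-1}\|\Sigma-\Sigma'\|_{\rm HS}^2\to0$ in probability.

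Let $\tilde T(\Sigma)=T(\Sigma+R)-\E_RT(\Sigma+R)$. The gradients of $T$ at $\Sigma+R$ and at $\Sigma'+R$ differ by at most $C(1+\|R\|^2)\|\Sigma-\Sigma'\|_{\rm HS}$ on the event $\|\Sigma\|\le2$, whose probability tends to $1$. On this event the Gaussian Poincar\'e inequality gives
\[
\E_R|\tilde T(\Sigma)-\tilde T(\Sigma')|^2\le CN^{-1}\|\Sigma-\Sigma'\|_{\rm HS}^2 .
\]
Thus $T(G)=\E[T\,|\,\Sigma]+\tilde T(\Sigma')+o(1)$ in probability, and $\tilde T(\Sigma')$ is independent of the eigenvalues. Up to additive constants,
\[
\E[T_1\,|\,\Sigma]=\sum|\sigma_i|^2,\qquad
\E[T_2\,|\,\Sigma]=\sum|\sigma_i|^4-\Big(2+\frac2N\Big)\sum|\sigma_i|^2 .
\]
Since $\E T(G)=0$, these converge to the limits of the centered linear statistics of $|\zeta|^2-1$ and $(1-|\zeta|^2)^2$. Dividing characteristic functions shows that $\tilde T(\Sigma')$ has a Gaussian limit too. So $(h,T)$ is jointly Gaussian. If $g$ vanishes on the unit circle, then by \eqref{e:rv} the covariance of its statistic with $h(\zeta)$ is $-g(\zeta)/2$. This proves \eqref{e:hdec}.

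Under $\zeta=z/\sqrt N$, the measure $\M_N$ equals $e^{pH}d^2z$ times a factor that converges to a positive constant. The last claim now follows from Theorem \ref{t:gin} and the independence of $\tilde T(\Sigma')$, by approximating $\phi$ from above and below with step functions.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

If $T$ in \eqref{e:hdec} is given the law $\mathcal N(0,1+\kappa)\otimes\mathcal N(\kappa,2)$, the field becomes $h^\kappa$. In particular, the right side of \eqref{e:main} is continuous in $\kappa\ge-1$.

Suppose first that $\kappa>-1$. Theorem \ref{t:comp} and Lemmas \ref{l:reg} and \ref{l:traces} give, for $\varphi\in C_c^\infty(\mathbb R^2)$,
\[
\E\big[e^{-\M_N(\phi)}\varphi(T(X))\big]\longrightarrow\E\big[e^{-c_\gamma\mu'(\phi^{1/p})}(\varphi w_\kappa)(T)\big].
\]
The vectors $T(X)$ are tight, so we may let $\varphi\uparrow1$. Weighting by $w_\kappa(T)$ turns $h$ into $h^\kappa$, and we obtain \eqref{e:main}. Convergence of Laplace functionals implies vague convergence in distribution.

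It remains to treat $\kappa=-1$, that is, $|\chi|=1$. The theorem is already proved under $\E_s$ for each $s<1$, and we need continuity at $s=1$. For $\rho\in C_c^\infty(\mathbb R)$ put
\[
F^\phi_\rho(X)=\int F^\phi(e^{y/N}X)\,\rho(y)\,dy .
\]
This is tame by the proof of Lemma \ref{l:reg}, and $\Dil F^\phi_\rho=-\frac12F^\phi_{\rho'}$. Using \eqref{e:id2} twice, together with $\Lap\Dil=\Dil\Lap+N^{-1}\Lap$, we get $\E_s\Lap^2F^\phi_\rho\approx\frac14\E_sF^\phi_{\rho''}$, which is bounded. So \eqref{e:id1} gives
\begin{equation}\label{e:lip}
|\E_1F_\rho^\phi-\E_sF_\rho^\phi|\le C_\rho(1-s).
\end{equation}
Write $\phi\ll\phi'$ if $\phi'>\phi$ on the support of $\phi$. For $|y|\le1$, the field $\Phi^\eta$ of $e^{y/N}X$ at $\zeta$ differs by $O(|y|)$ from that of $X$ at $e^{-y/N}\zeta$. Let $\phi\ll\phi'\ll\phi''$, and let $\rho$ be a probability density supported close enough to $0$. Then $F^{\phi''}\le F_\rho^{\phi'}\le F^\phi$ for large $N$. By \eqref{e:lip},
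\[
\E_1F^{\phi''}\le\E_sF^\phi+C_\rho(1-s),\qquad\E_sF^{\phi''}\le\E_1F^\phi+C_\rho(1-s).
\]
Let $N\to\infty$ and then $s\to1$. Finally let $\phi\uparrow\phi''$ in the first inequality and $\phi''\downarrow\phi$ in the second. This proves \eqref{e:main} for $\kappa=-1$. \qed

\subsection{Proof of Corollary \ref{c:max}}

Let $M=\max_K\Phi_N-m_N$, and let $K^+$ be the $N^{-1/2}$-neighborhood of $K$. For $\gamma>3$, \eqref{e:sub} and a pointwise bound give
\begin{equation}\label{e:sand}
e^{\gamma M}\le\gamma\,\M_N^\gamma(K^+),\qquad\M_N^\gamma(K)\le e^{(\gamma-3)M}\M_N^3(K).
\end{equation}
Put $\alpha=\gamma_c/\gamma$. Since $\mu'_\kappa(\partial K)=0$, Theorem \ref{t:main} shows that $\M_N^\gamma(K)$ and $\M^\gamma_N(K^+)$ both converge in law to $(c_\gamma\mu'_\kappa(K))^{1/\alpha}\mathcal S_\alpha$. Here $\mathcal S_\alpha$ is independent of $\mu'_\kappa$ and $\E e^{-\theta\mathcal S_\alpha}=e^{-\theta^\alpha}$. This limit is positive and finite, so \eqref{e:sand} with $\gamma=4$ shows that $M$ is tight.

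By \eqref{e:sand} again, the L\'evy distance between any subsequential limit law of $M$ and the law of
\[
\gamma_c^{-1}\big(\log c_\gamma+\log\mu'_\kappa(K)+\alpha\log\mathcal S_\alpha\big)
\]
tends to $0$ as $\gamma\to\infty$. The identity $\E\exp(-e^{(\alpha\log\mathcal S_\alpha-y)/\alpha})=\exp(-e^{-y})$ shows that $\alpha\log\mathcal S_\alpha$ converges to a standard Gumbel variable as $\alpha\to0$. Hence $c_\gamma$ converges to some $c_*\in(0,\infty)$, and every subsequential limit of $M$ has the stated law. \qed

{\small
\begin{thebibliography}{99}
\bibitem{Ai} E.~A\"id\'ekon. Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} 41, 2013.
\bibitem{AEK} J.~Alt, L.~Erd\H{o}s and T.~Kr\"uger. Local inhomogeneous circular law. \emph{Ann. Appl. Probab.} 28, 2018.
\bibitem{BS} Z.~D.~Bai and J.~W.~Silverstein. CLT for linear spectral statistics of large-dimensional sample covariance matrices. \emph{Ann. Probab.} 32, 2004.
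\bibitem{BKY} R.~Bauerschmidt, A.~Knowles and H.-T.~Yau. Local semicircle law for random regular graphs. \emph{Comm. Pure Appl. Math.} 70, 2017.
\bibitem{Be1} R.~J.~Berman. Sharp asymptotics for Toeplitz determinants and convergence towards the Gaussian free field on Riemann surfaces. \emph{Int. Math. Res. Not.}, 2012.
\bibitem{Be2} R.~J.~Berman. The spherical ensemble and quasi-Monte-Carlo designs. arXiv:1906.08533.
\bibitem{BH} F.~Bertacco and M.~Hairer. Uniqueness of supercritical Gaussian multiplicative chaos. arXiv:2504.07552.
\bibitem{BL} M.~Biskup and O.~Louidor. Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} 330, 2018.
\bibitem{BDHK} P.~Bourgade, G.~Dubach, L.~Hartung and A.~Keles. Fisher--Hartwig asymptotics for non-Hermitian random matrices. Preprint, 2025.
\bibitem{BDZ} M.~Bramson, J.~Ding and O.~Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69, 2016.
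\bibitem{CFG} Y.~Cai, X.~Fang and F.~Guo. Critical characteristic-polynomial chaos for complex iid matrices. arXiv:2611.01794.
\bibitem{CMN} R.~Chhaibi, T.~Madaule and J.~Najnudel. On the maximum of the C$\beta$E field. \emph{Duke Math. J.} 167, 2018.
\bibitem{CLmax} G.~Cipolloni and B.~Landon. Maximum of the characteristic polynomial of i.i.d.\ matrices. \emph{Comm. Pure Appl. Math.}, 2025.
\bibitem{CL} G.~Cipolloni and B.~Landon. Gaussian Multiplicative Chaos for i.i.d.\ matrices. arXiv:2605.29962.
\bibitem{DRSV} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas. Renormalization of critical Gaussian multiplicative chaos and KPZ relation. \emph{Comm. Math. Phys.} 330, 2014.
\bibitem{FHK} Y.~V.~Fyodorov, G.~A.~Hiary and J.~P.~Keating. Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function. \emph{Phys. Rev. Lett.} 108, 2012.
\bibitem{GP} S.~Ghosh and Y.~Peres. Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues. \emph{Duke Math. J.} 166, 2017.
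\bibitem{KMT} J.~Koml\'os, P.~Major and G.~Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF.~I. \emph{Z. Wahrsch. Verw. Gebiete} 32, 1975.
\bibitem{Ko} E.~Kostlan. On the spectra of Gaussian matrices. \emph{Linear Algebra Appl.} 162--164, 1992.
\bibitem{La} G.~Lambert. Maximum of the characteristic polynomial of the Ginibre ensemble. \emph{Comm. Math. Phys.} 378, 2020.
\bibitem{LLZ} G.~Lambert, T.~Lebl\'e and O.~Zeitouni. Law of large numbers for the maximum of the two-dimensional Coulomb gas potential. arXiv:2303.09912.
\bibitem{MRV} T.~Madaule, R.~Rhodes and V.~Vargas. Glassy phase and freezing of log-correlated Gaussian potentials. \emph{Ann. Appl. Probab.} 26, 2016.
\bibitem{PZ} E.~Paquette and O.~Zeitouni. The extremal landscape for the C$\beta$E ensemble. arXiv:2209.06743.
\bibitem{PDL} A.~Poinas, B.~Delyon and F.~Lavancier. Mixing properties and central limit theorem for associated point processes. \emph{Bernoulli} 25, 2019.
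\bibitem{Po} E.~Powell. Critical Gaussian chaos: convergence and uniqueness in the derivative normalisation. \emph{Electron. J. Probab.} 23, 2018.
\bibitem{RV} B.~Rider and B.~Vir\'ag. The noise in the circular law and the Gaussian free field. \emph{Int. Math. Res. Not.}, 2007.
\bibitem{Ro} M.~I.~Roberts. A simple path to asymptotics for the frontier of a branching Brownian motion. \emph{Ann. Probab.} 41, 2013.
\bibitem{SX} K.~Schnelli and Y.~Xu. Convergence rate to the Tracy--Widom laws for the largest eigenvalue of Wigner matrices. \emph{Comm. Math. Phys.} 393, 2022.
\bibitem{TV} T.~Tao and V.~Vu. Random matrices: universality of local spectral statistics of non-Hermitian matrices. \emph{Ann. Probab.} 43, 2015.
\end{thebibliography}
}

\end{document}
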